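\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor={blue}]{hyperref}
\swapnumbers

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\e}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\mean}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\title{Periodic points from prescribed perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37E30, 37C25, 37C29, 53D40}

\begin{document}

\begin{abstract}
The smooth closing lemma for area preserving surface maps finds a periodic
orbit at some unknown parameter of a path of perturbations. We show that the
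path is not needed. If a map with rational flux has no periodic point in an
open set, then every Hamiltonian perturbation supported in that set with
non zero Calabi invariant has one, whatever its size or sign. This holds in
every genus and isotopy class, and also for many maps with irrational flux.
We prove as well an equidistribution theorem with no genericity assumption:
there is a limit of periodic orbits which gives its exact area to every lobe,
and to every polygon, of every homoclinic tangle. Both results come from a limit
of periodic orbits that links each periodic orbit as the area does.
They apply to the standard map for all values of the parameter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Let $S$ be a closed connected oriented surface with an area form $\omega$ of
total area one, and let $m$ be the corresponding measure. Maps, functions and
forms are $C^\infty$ unless we say otherwise. Let $f:S\to S$ be a
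diffeomorphism which is {\it area preserving}, that is, $f^*\omega=\omega$.

The {\it mapping torus} of $f$ is
$$
Y=[0,1]\times S\,/\,(1,x)\sim(0,f(x)).
$$
It carries a fibration $t:Y\to\R/\Z$, the vector field $V=\partial_t$ and a
closed 2-form $\Omega$ induced by $\omega$. We orient $Y$ by $dt\wedge\Omega$
and regard the periodic orbits of $f$ as closed orbits of $V$.

The map $f$ is {\it rational} if $[\Omega]\in H^2(Y,\Q)$. Hamiltonian
diffeomorphisms are rational, and so is every $f$ whose action on $H_1(S,\R)$
does not have the eigenvalue $1$. Rational maps are dense among area
preserving ones. We call $f$ {\it balanced} if $[\Omega]$ is Poincar\'e dual
to a real linear combination of closed orbits. Rational maps are balanced
(Corollary~\ref{ratbal}). So is any map whose closed orbits span $H_1(Y,\R)$,
whatever its flux.

A {\it Hamiltonian supported in} an open set $U\subset S$ is a function $H$
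with compact support in $]0,1[\times U$. Let $\varphi_H$ be the time one map
of the vector field $X_t$ given by $i_{X_t}\omega=dH_t$. The perturbed map and
the {\it Calabi invariant} are
$$
f_H=f\circ\varphi_H,\qquad \Cal(H)=\int_Y H\,dt\wedge\Omega .
$$

Let $\cP(f)$ be the weak$^*$ closure of the set of invariant probabilities
with finite support. We say that the periodic orbits of $f$
{\it equidistribute} if $m\in\cP(f)$.

Let $p$ be a hyperbolic periodic point. Its {\it branches} are the
components of $W^s_p-\{p\}$ and $W^u_p-\{p\}$ in the intrinsic topology of
these curves. Two branches {\it cross} at $z$ if they contain small arcs around
$z$ which meet only at $z$, where one arc changes side with respect to the other.
Transversal intersections are crossings. A {\it homoclinic polygon} is a
closed disk whose boundary consists of finitely many arcs, lying alternately in
one stable branch and in one unstable branch of $p$, such that these two
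branches cross at every vertex. A polygon with two sides is a {\it lobe}.

Poincar\'e asked whether periodic and homoclinic points abound in conservative
systems. Generic area preserving maps have homoclinic points \cite{LCS}.
Oliveira and Contreras~\cite{OC}, extending work of Mather~\cite{Mat},
obtained them in genus $0$ and $1$ from hypotheses that can be checked on a
given map, such as the standard map. For periodic points, the following
is known.

\begin{Theorem}[\cite{CPZ}, \cite{EH}, \cite{CPPZ}, \cite{Pra}]\label{T1}
Let $f$ be rational.
\begin{enumerate}
\item If $H\ge0$ is a non zero Hamiltonian supported in $U$, then for some
$s\in[0,1]$ the map $f_{sH}$ has a periodic point in $U$.
\item For a generic Hamiltonian $H$ the periodic orbits of $f_H$ equidistribute.
\end{enumerate}
\end{Theorem}

This line of work started with Irie~\cite{Iri1}, \cite{Iri2} and Asaoka and
Irie~\cite{AI}. The first item is proved by showing that certain spectral
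invariants cannot stay constant along the path $f_{sH}$. That argument does not
say which $s$ works, and it leaves room for a Cantor set of parameters which do
not. Neither item gives information on a map chosen in advance.

We prove two theorems which do. In the first one the perturbation is prescribed.

\begin{Theorem}\label{T2}
Let $f$ be a balanced area preserving diffeomorphism of $S$, for instance a
rational one. Let $U$ be an open set without periodic points of $f$.
Then for every Hamiltonian $H$ supported in $U$ with $\Cal(H)\ne0$, the map
$f_H$ has a periodic point in $U$.
\end{Theorem}

There is no condition on the sign or the size of $H$, and no non degeneracy
assumption. The hypothesis on $f$ cannot be dropped: by a theorem of
Herman~\cite[Annexe]{Her}, small Hamiltonian perturbations of a Diophantine
translation of the torus have no periodic points. Nor can the hypothesis on
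$H$: if $U$ is invariant and $h$ is generated by a Hamiltonian supported in $U$,
then $hfh^{-1}=f_H$ with $H$ supported in $U$ and $\Cal(H)=0$.

Since no path is involved, the perturbations may be taken from a totally
disconnected set.

\begin{Corollary}\label{C1}
Let $f$ be rational.
\begin{enumerate}
\item If $H$ is supported in $U$ and $\Cal(H)\neq0$, then $f_{sH}$ has a periodic
point in $U$ for all $s\in\R$, with at most one exception.
\item Let $H_n$ be Hamiltonians with $\Cal(H_n)\ne0$ and
$\sum_n\Vert H_n\Vert_{C^n}<\infty$. Suppose that each non-empty open subset of
$]0,1[\times S$ contains the support of some $H_n$. Let $H=\sum_n e_nH_n$, where
the $e_n\in\{0,1\}$ are independent tosses of a fair coin. Then almost surely
the periodic points of $f_H$ are dense.
\end{enumerate}
\end{Corollary}

Irrational rotations of the sphere show that equidistribution may fail for a given
map. The second theorem says that it never fails on the sets cut out by
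homoclinic tangles.

\begin{Theorem}\label{T3}
Let $f$ be a balanced area preserving diffeomorphism of $S$. There is
$\alpha\in\cP(f)$ such that
$$
\alpha(D)=m(D)
$$
for every homoclinic polygon $D$ of every hyperbolic periodic point of $f$.

In particular, suppose that for every $\e>0$ there are homoclinic polygons with
disjoint interiors, diameters less than $\e$ and total area larger than $1-\e$.
Then the periodic orbits of $f$ equidistribute.
\end{Theorem}

We do not obtain bounds on the periods, and we do not determine $\alpha$ on sets
other than these polygons.

The measure $\alpha$ is produced in Theorem~\ref{T4}. Its defining property is
that it links every periodic orbit in the same way as $m$ does. If
Theorem~\ref{T2} failed, then $f$ and $f_H$ would have the same periodic orbits,
and each map would have such a measure. We compute the linking of these two
measures once with $f$ and once with $f_H$, and the answers differ by $2\Cal(H)$.

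Several ideas used here are due to others. The Calabi invariant was interpreted
as an average linking number by Fathi, see Gambaudo and Ghys~\cite{GG}.
Hutchings~\cite{Hut1} compared it with the mean actions of periodic orbits of disk
maps. For pseudo-rotations of the disk it equals the rotation number \cite{Pir},
and this gives the analogue of Theorem~\ref{T2} for those maps. Inequalities like
Proposition~\ref{P1} were obtained from equidistribution by Bechara Senior,
Hryniewicz and Salom\~ao~\cite{BHS}, see also \cite{PP}. Hutchings~\cite{Hut2}
proved one for Reeb flows without genericity, under conditions on the boundary
orbits of a surface, by inflating the contact form in a slab. We inflate along
periodic orbits instead. A related use of closed forms on the complement of
finitely many Reeb orbits appears in \cite{Two}. The differentiation of spectral
invariants follows \cite{Iri2} and \cite{Pra}. Theorem~\ref{T3} is modelled on
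the formula of MacKay, Meiss and Percival~\cite{MMP} for the area of a lobe, and on
Otal's recovery of a measure from periodic data~\cite{Ota}. The only deep
result that we use is the Weyl law for periodic Floer homology, stated as
Theorem~\ref{Weyl}.

Section~\ref{S2} collects what we need on linking and on spectral invariants.
The measure $\alpha$ is constructed in section~\ref{S3}. Theorem~\ref{T2} and
Corollary~\ref{C1} are proved in section~\ref{S4}, and Theorem~\ref{T3} in
section~\ref{S5}. Section~\ref{S6} deals with the standard map.

\section{Linking with periodic orbits.}\label{S2}

\subsection{Positive forms and invariant measures.}

A closed 2-form on $Y$ is {\it positive} if it restricts to a positive area form
on each fiber of $t$. Its kernel contains a unique vector field on which $dt=1$.
The flow of this field identifies $Y$ with the mapping torus of an area preserving
return map, so our definitions apply to any positive form. For $H\in C^\infty(Y)$
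the form $\Omega_H=\Omega+dH\wedge dt$ is positive, and
$dt\wedge\Omega_H=dt\wedge\Omega$. We denote its vector field by $V_H$. When $H$
is a Hamiltonian the return map is $f_H$.

We identify an $f$-invariant measure $\mu$ with the $V$-invariant measure
$dt\times\mu$. The compact set of invariant probabilities is denoted by $\cM$,
and the total variation by $\Vert\cdot\Vert$. A periodic orbit $\gamma$ of
minimal period $T(\gamma)$ is identified with its counting measure, of mass
$T(\gamma)$. Two signed invariant measures are {\it homologous} if they give the
same integral to $\beta(V)$ for every closed 1-form $\beta$ on $Y$. Thus $f$ is
balanced if and only if $m$ is homologous to a real combination of periodic orbits.

\subsection{Linking forms.}\label{ss22}

Let $\Gamma=\gamma_1\cup\dots\cup\gamma_n$ be a union of periodic orbits, possibly
empty, and write $T_i=T(\gamma_i)$. The {\it blow up} $Y_\Gamma$ is the compact
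manifold obtained by replacing each point of $\Gamma$ by its circle of normal
directions. The field $V$ lifts to a smooth field on $Y_\Gamma$, tangent to the
boundary tori.

A {\it tube} around $\gamma_i$ is a closed neighborhood with coordinates
$(\tau,z)\in\R/T_i\Z\times\{|z|\le r_0\}$, such that $t=\tau$ mod $1$,
$\gamma_i=\{z=0\}$, and $z=x+iy=re^{i\theta}$ is positively oriented on the
fibers. Then $(\tau,r,\theta)$ are coordinates on the blow up. In a tube
$$
V=\partial_\tau+X,\qquad v:=d\theta(X),
$$
where $X$ is tangent to the fibers and vanishes on $\gamma_i$. The function
$v(\tau,r,\theta)$ is smooth up to $r=0$. The {\it rotation number} of
$\gamma_i$ in this tube is
$$
\rho_i=\lim_{k\to\infty}\frac{\vartheta(kT_i)-\vartheta(0)}{2\pi k},
\qquad\text{where}\quad \dot\vartheta=v(\tau,0,\vartheta).
$$
It does not depend on the solution $\vartheta$. Replacing $z$ by
$e^{2\pi ik\tau/T_i}z$ adds $2\pi k/T_i$ to $v$. Hence we can choose the tube
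so that $v$ has a prescribed sign.

A {\it linking form} is a smooth 1-form $\beta$ on some $Y_\Gamma$ such that
$d\beta=a_0\Omega$ for a constant $a_0$. Since $\Gamma$ can be enlarged, linking
forms make up a vector space. The {\it residue} $a_i$ of $\beta$ at $\gamma_i$ is
its integral over a circle $\{\tau=\text{const},\,r=0\}$. The {\it source} of
$\beta$ is the signed measure
$$
\sigma_\beta=a_0\,m+\textstyle\sum_i a_i\gamma_i .
$$

In a tube $\Omega$ has a smooth primitive, and the first cohomology of the blown
up tube is spanned by $d\tau$ and $d\theta$. Therefore, after subtracting from
$\beta$ the differential of a smooth function on $Y_\Gamma$, we have
\begin{equation}\label{normal}
\beta=\beta_i+\frac{a_i}{2\pi}\,d\theta\quad\text{in the tube of }\gamma_i,
\end{equation}
where $\beta_i$ is smooth across $\gamma_i$.

Every invariant measure $\mu$ has an invariant lift $\widehat\mu$ to $Y_\Gamma$.
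The {\it mean} of $\beta$ is
$$
\mean\beta\mu=\int\beta(V)\,d\widehat\mu .
$$
Exact forms have mean zero. By \eqref{normal} and the uniqueness of the rotation
number, the mean does not depend on the lift, and
\begin{equation}\label{means}
\mean\beta{\gamma_i}=\int_{\gamma_i}\beta_i+a_i\rho_i,\qquad
\mean\beta\gamma=\int_\gamma\beta\quad(\gamma\not\subset\Gamma),\qquad
\mean\beta m=\int_Y\beta\wedge\Omega .
\end{equation}
If $\mu_j\to\mu$ in $\cM$, then any limit of lifts of the $\mu_j$ is an invariant
lift of $\mu$. So $\mean\beta\cdot$ is continuous on $\cM$. We extend it linearly
to signed measures.

We shall need to smooth out the poles of $\beta$. Fix a non decreasing function
$\chi:[0,\infty[\to[0,1]$ which is $0$ near $0$ and $1$ on $[1,\infty[$, and put
$\chi_\e(r)=\chi(r/\e)$ for $\e<r_0$. Take disjoint tubes and assume
\eqref{normal}. Let $\beta^\e$ be equal to $\beta$ outside the tubes and to
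$\beta_i+\frac{a_i}{2\pi}\chi_\e\,d\theta$ in them. This is a smooth form on $Y$, and
\begin{equation}\label{eta}
d\beta^\e=a_0\Omega+\sum_ia_i\eta_i^\e,\qquad
\eta^\e_i=\frac{d(\chi_\e d\theta)}{2\pi}=\varrho_\e\,dx\wedge dy,\qquad
\varrho_\e=\frac{\chi_\e'(r)}{2\pi r}\ge0 .
\end{equation}
The form $\eta^\e_i$ is supported in $\{r\le\e\}$ and is Poincar\'e dual to
$\gamma_i$. Since $v$ is bounded and $d\theta\wedge\eta_i^\e=0$,
\begin{equation}\label{limits}
\lim_{\e\to0}\int_Y\beta^\e\wedge\Omega=\mean\beta m,\qquad
\lim_{\e\to0}\int_Y\beta^\e\wedge\eta_i^\e=\int_{\gamma_i}\beta_i .
\end{equation}

\subsection{Symmetry and continuity of linking.}

The number $\mean\beta{\sigma_{\beta'}}$ is the linking number of the two sources.

\begin{Lemma}\label{Lsym}
For any two linking forms,
$\mean\beta{\sigma_{\beta'}}=\mean{\beta'}{\sigma_\beta}$.
\end{Lemma}

\begin{proof}
We may assume that both forms satisfy \eqref{normal}, for the same $\Gamma$ and the
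same tubes. By \eqref{means}, \eqref{eta} and \eqref{limits},
$$
\lim_{\e\to0}\int_Y\beta^\e\wedge d\beta'^{\,\e}
=a_0'\mean\beta m+\sum_ia_i'\int_{\gamma_i}\beta_i
=\mean\beta{\sigma_{\beta'}}-\sum_ia_ia_i'\rho_i .
$$
The left side is symmetric by Stokes' theorem, and the last sum is symmetric too.
\end{proof}

\begin{Lemma}\label{Leq}
To each real combination $\nu$ of periodic orbits homologous to $m$ one can
associate a linking form $\beta_\nu$ with source $\nu-m$, in such a way that for
every $R$ the functions
$$
\cM\ni\mu\mapsto\mean{\beta_\nu}\mu,\qquad \Vert\nu\Vert\le R,
$$
are uniformly bounded and equicontinuous.
\end{Lemma}

\begin{proof}
Let $Z=\{(y,y')\in Y\times Y\,|\,t(y)=t(y')\}$ be the mapping torus of $f\times f$.
The diagonal $\Delta\subset Z$ has codimension two, and we orient its normal bundle
by the fibers of the first factor. The field $(V,V)$ is tangent to $\Delta$, so it
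lifts to the blow up $Z_\Delta$. Let $\Theta$ be a global angular form of the normal
bundle, multiplied by a cut off function \cite[\S6]{BT}. This is a smooth 1-form on
$Z_\Delta$, its integral on the normal circles is one, and $d\Theta=-\Phi$ for a
2-form $\Phi$ which is smooth on $Z$.

For invariant measures $\mu,\mu'$ let $I(\mu,\mu')$ be the integral of $\Theta(V,V)$
with respect to an invariant lift of $dt\times\mu\times\mu'$ to $Z_\Delta$. This does
not depend on the lift. Indeed, the mass of $\mu\times\mu'$ on the diagonal is carried
by the common atoms of $\mu$ and $\mu'$, which form countably many periodic orbits.
Over each of them lies a torus in $\partial Z_\Delta$. On this torus $\Theta$ is
closed and the flow is the suspension of a circle diffeomorphism, so all its invariant
probabilities give the same integral. Taking limits of lifts as before, we see that $I$
is continuous on $\cM\times\cM$. Hence it is bounded and uniformly continuous there.

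Let $\gamma$ be a periodic orbit of period $T$, parametrized so that
$t(\gamma(\tau))=\tau$ mod $1$. Consider
$$
W=\{(y,\tau)\in Y\times\R/T\Z\,|\,t(y)=\tau \text{ mod }1\},\qquad
\pi(y,\tau)=y,\qquad j(y,\tau)=(y,\gamma(\tau)).
$$
The map $\pi:W\to Y$ is a covering with $T$ sheets. The map $j:W\to Z$ is transversal to
$\Delta$, and $\pi$ sends $j^{-1}(\Delta)$ bijectively onto $\gamma$. Let $B_\gamma$ and
$\Phi_\gamma$ be the sums of $j^*\Theta$ and of $j^*\Phi$ over the sheets. Then $B_\gamma$ is
smooth on $Y_\gamma$ and has residue one, $\Phi_\gamma$ is smooth on $Y$, and
$dB_\gamma=-\Phi_\gamma$. By Stokes' theorem $\Phi_\gamma$ is Poincar\'e dual to $\gamma$.
The derivatives of $\gamma$ are bounded in terms of $V$, so
$\Vert\Phi_\gamma\Vert_{C^2}\le CT$ with $C$ independent of $\gamma$. Finally $j$ sends
$(V,\partial_\tau)$ to $(V,V)$, and therefore
$\int B_\gamma(V)\,d\widehat\mu=I(\mu,\gamma)$.

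If $\nu=\sum a_i\gamma_i$ is homologous to $m$, then $\sum a_i\Phi_{\gamma_i}-\Omega$ is
exact. Let $b_\nu$ be its primitive given by Hodge theory for a fixed metric. It satisfies
$\Vert b_\nu\Vert_{C^1}\le C(1+\Vert\nu\Vert)$. The form
$\beta_\nu=\sum a_iB_{\gamma_i}+b_\nu$ has differential $-\Omega$ and residues $a_i$, and
$$
\mean{\beta_\nu}\mu=\sum_ia_iT_i\;I(\mu,\gamma_i/T_i)+\int b_\nu(V)\,d\mu .
$$
Here $\sum|a_i|T_i=\Vert\nu\Vert\le R$ and the functions $b_\nu(V)$ lie in a compact subset
of $C^0(Y)$. The lemma follows.
\end{proof}

\subsection{The Weyl law.}

An {\it orbit set of degree $d$} is a finite sum of closed orbits, repetitions allowed, whose
periods add up to $d$. The following summarizes the properties of the spectral invariants of
periodic Floer homology, see \cite[Theorem~1.5 and \S5]{CPZ}, or \cite[\S4 and \S8]{EH}
together with \cite{CPPZ}. Our $c_d(H)$ is the invariant of those papers plus the
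integral of $H\,dt$ over the reference cycle.

\begin{Theorem}\label{Weyl}
Let $\Omega_*$ be a positive form with rational class, whose fibers have area $A$. For all $d$
in an infinite set of positive integers there are a 1-cycle $o_d$ in $Y$ and a function
$c_d:C^\infty(Y)\to\R$ with the following properties.
\begin{enumerate}
\item $|c_d(H)-c_d(K)|\le d\,\Vert H-K\Vert_{C^0}$.
\item For every $H$ there are an orbit set $o$ of degree $d$ of $\Omega_*+dH\wedge dt$ and an
integral 2-chain $\Sigma$ with $\partial\Sigma=o-o_d$, such that
$c_d(H)=\int_\Sigma\Omega_*+\int_oH\,dt$.
\item $\lim_{d\to\infty}\frac1d\big(c_d(H)-c_d(0)\big)=\frac1A\int_YH\,dt\wedge\Omega_*$ for every $H$.
\end{enumerate}
\end{Theorem}

We need to allow deformations which change the area form of the fibers. Let $\Lambda$ be the convex
set of smooth 1-forms $\lambda$ on $Y$ such that $\Omega_\lambda=\Omega_*+d\lambda$ is positive,
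and let $V_\lambda$ be the vector field of $\Omega_\lambda$.

\begin{Lemma}\label{LW}
For $\Omega_*$ and $d$ as in Theorem~\ref{Weyl} there are functions $c_d:\Lambda\to\R$ such that
every smooth path $(\lambda_s)_{s\in[a,b]}$ in $\Lambda$ satisfies:
\begin{enumerate}
\item[(a)] $\displaystyle\lim_{d\to\infty}\frac{c_d(\lambda_b)-c_d(\lambda_a)}d
=\frac1A\int_a^b\!\!\int_Y\dot\lambda_s\wedge\Omega_{\lambda_s}\,ds$.
\item[(b)] If $\int_\zeta\dot\lambda_s\le kM$ for every $s$ and every closed orbit $\zeta$ of
$V_{\lambda_s}$ of period $k\le d$, then $c_d(\lambda_b)-c_d(\lambda_a)\le d\,(b-a)M$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use Moser's method. For $\lambda\in\Lambda$ and $u\in[0,1]$ put $G_u=\lambda(V_{u\lambda})$.
The form $G_u\,dt-\lambda$ vanishes on $V_{u\lambda}$, so it equals $i_{W_u}\Omega_{u\lambda}$ for a
unique field $W_u$ tangent to the fibers. The isotopy $\phi_u$ generated by $W_u$ preserves $t$ and
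satisfies $\frac d{du}\phi_u^*\Omega_{u\lambda}=d(G_u\circ\phi_u)\wedge dt$. Thus
$$
\phi_1^*\Omega_\lambda=\Omega_*+dH^\lambda\wedge dt,\qquad
H^\lambda:=\int_0^1G_u\circ\phi_u\,du .
$$
Define $c_d(\lambda)=c_d(H^\lambda)$. We have $\phi_u^*(dt\wedge\Omega_{u\lambda})=dt\wedge\Omega_*$ and
$G_u\,dt\wedge\Omega_{u\lambda}=\lambda\wedge\Omega_{u\lambda}$. Therefore
$$
\int_YH^\lambda\,dt\wedge\Omega_*=\int_Y\lambda\wedge\Omega_*+\frac12\int_Y\lambda\wedge d\lambda .
$$
Along a path the derivative of the right side is $\int_Y\dot\lambda_s\wedge\Omega_{\lambda_s}$. This
proves (a).

Let $c$ be a loop and $C$ the cylinder swept by the loops $\phi_uc$. Differentiation in $u$ shows that
$\int_cH^\lambda dt=\int_{\phi_1c}\lambda+\int_C\Omega_*$. Now take $\lambda=\lambda_s$, write
$H_s=H^{\lambda_s}$, and let $\xi$ be the velocity field of $\phi_1$ with respect to $s$. Then
$$
\int_c\dot H_s\,dt=\int_{\phi_1c}\big(\dot\lambda_s+i_\xi\Omega_{\lambda_s}\big).
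$$
If $c$ is a closed orbit of $\Omega_*+dH_s\wedge dt$, then $\phi_1c$ is a closed orbit of
$V_{\lambda_s}$ and the second term vanishes on it. So the hypothesis of (b) says that
$\int_c\dot H_s\,dt\le kM$ for all such $c$ of period $k\le d$.

Let $\delta>0$. By compactness this inequality persists, with $M+\delta$ in place of $M$, under small
perturbations of the path $H_s$. By property (1) these change $c_d$ as little as we wish. By parametric
transversality \cite[Lemma~3.2]{Pra} we may thus assume that for $s$ in an open set of full measure the
closed orbits of period at most $d$ are non degenerate. Near such an $s$ there are finitely many orbit sets
$o$ of degree $d$, and they vary smoothly. By property (2) the graph of $s\mapsto c_d(H_s)$ is then contained in
countably many smooth graphs, whose slopes are $\int_o\dot H_s\,dt\le d(M+\delta)$. By property (1) the function
$c_d(H_s)$ is Lipschitz, and at almost every point where it agrees with a smooth function the two
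have the same derivative. So its derivative is at most $d(M+\delta)$ almost everywhere, and (b) follows.
\end{proof}

\begin{Corollary}\label{ratbal}
A rational map is balanced.
\end{Corollary}

\begin{proof}
Let $\beta$ be a closed form on $Y$ whose integral on every closed orbit is zero. Apply Lemma~\ref{LW} with
$\Omega_*=\Omega$, $\lambda_s=\pm s\beta$ and $M=0$. We get $\int_Y\beta\wedge\Omega=0$. By duality, the
Poincar\'e dual of $[\Omega]$ lies in the span of the closed orbits.
\end{proof}

\section{Periodic orbits link like the area.}\label{S3}

\begin{Theorem}\label{T4}
If $f$ is balanced, there is $\alpha\in\cP(f)$ such that $\mean\beta\alpha=\mean\beta m$ for every
linking form $\beta$.
\end{Theorem}

This follows from a statement on a single form.

\begin{Proposition}\label{P1}
If $f$ is balanced and $\beta$ is a linking form, then
$$
\mean\beta m\le M:=\sup_\gamma\frac{\mean\beta\gamma}{T(\gamma)},
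$$
where $\gamma$ runs over all the periodic orbits of $f$.
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{T4}]
Given finitely many linking forms, their means define a continuous affine map $\cM\to\R^k$. The image of
$\cP(f)$ is compact, convex and non-empty. By Proposition~\ref{P1}, applied to the linear combinations of
these forms, no hyperplane separates it strictly from the image of $m$. So it contains the image of $m$.
Thus the closed subsets $\{\mu\in\cP(f)\,|\,\mean\beta\mu=\mean\beta m\}$ have the finite intersection
property, and we take $\alpha$ in their intersection.
\end{proof}

The rest of this section proves Proposition~\ref{P1}. We would like to apply Lemma~\ref{LW} to the path
$s\beta$, but $\beta$ has poles. We first put some extra area in thin tubes around them. Then we show that
the tubes can be shrunk at a cost which is uniform in $d$.

\subsection{Inflation along periodic orbits.}

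Let $\beta$ be defined on $Y_\Gamma$, with $d\beta=a_0\Omega$ and residues $a_i$. Adding orbits with residue
zero, we assume that $\gamma_1,\dots,\gamma_n$ span the same subspace of $H_1(Y,\R)$ as all the closed orbits.
Choose disjoint tubes such that
\begin{equation}\label{sign}
a_i\,v\ge0\quad\text{in the tube of }\gamma_i,
\end{equation}
and assume \eqref{normal}. The constants $C$ and the terms $O(\delta)$ below depend only on these data.

Fix $0<\delta<1$. The duals of the $\gamma_i$ span a rational subspace of $H^2(Y,\R)$, which contains
$[\Omega]$ because $f$ is balanced. So there are $w_i\in\,]0,\delta[$ such that the positive form
$$
\Omega_*=\Omega+\textstyle\sum_iw_i\,\eta_i^{\e_*},\qquad \e_*=r_0/2,
$$
has rational class. Its fibers have area $A=1+\sum w_iT_i=1+O(\delta)$. Let $c_d$ be the functions given by
Lemma~\ref{LW} for $\Omega_*$.

Choose $s_1\in\,]0,\delta[$ so small that for all $s\in[0,s_1]$
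$$
\tfrac12\le1+sa_0\le2\qquad\text{and}\qquad w_i(s):=w_i+sa_i\in\,]0,2\delta[ .
$$
For $s\in[0,s_1]$ and $0<\e\le\e_*$ consider the smooth 1-form
$$
\lambda_{s,\e}=s\beta^\e+\sum_i\frac{w_i}{2\pi}(\chi_\e-\chi_{\e_*})\,d\theta,
$$
where the $i$-th term of the sum is supported in the tube of $\gamma_i$. By \eqref{eta},
$$
\Omega_{s,\e}:=\Omega_*+d\lambda_{s,\e}=(1+sa_0)\,\Omega+\textstyle\sum_iw_i(s)\,\eta^\e_i
$$
is positive. Let $V_{s,\e}$ be its vector field. It equals $V$ outside the sets $\{r\le\e\}$. In the tube of
$\gamma_i$ the forms $\Omega$ and $\eta_i^\e$ are the contractions of $d\tau\wedge dx\wedge dy$ with $\kappa V$
and with $\varrho_\e\partial_\tau$, for a function $\kappa>0$. Therefore
\begin{equation}\label{field}
V_{s,\e}=\partial_\tau+\psi X,\qquad
\psi=\frac{(1+sa_0)\kappa}{(1+sa_0)\kappa+w_i(s)\varrho_\e}\in\,]0,1] .
\end{equation}
So inflation only slows down the motion across the tube. Since $X$ vanishes on $\gamma_i$,
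\begin{equation}\label{close}
|V_{s,\e}-V|\le C\e .
\end{equation}

\subsection{The width of the tubes does not matter.}

\begin{Lemma}\label{Lwidth}
For all $d$, $s\in[0,s_1]$ and $0<\e<\e_0\le\e_*$,
$$
|c_d(\lambda_{s,\e})-c_d(\lambda_{s,\e_0})|\le C\,d\,\e_0^2 .
$$
\end{Lemma}

\begin{proof}
The form $\partial_\e\lambda_{s,\e}$ vanishes outside the tubes and equals
$\frac{w_i(s)}{2\pi}\,\partial_\e\chi_\e\,d\theta$ in the tube of $\gamma_i$. We have
$\partial_\e\chi_\e=-\frac r\e\chi_\e'(r)=-2\pi r^2\varrho_\e/\e$, which vanishes for $r>\e$. By \eqref{field},
$w_i(s)\varrho_\e\psi\le2\kappa$. Hence
$$
|\partial_\e\lambda_{s,\e}(V_{s,\e})|=\frac{r^2}\e\;w_i(s)\varrho_\e\psi\;|v|\le C\e .
$$
Now apply Lemma~\ref{LW}(b) to the path $\e\mapsto\lambda_{s,\e}$ and to its reverse.
\end{proof}

\subsection{The closed orbits for thin tubes.}

\begin{Lemma}\label{Lthin}
Fix $d$. If $\e$ is small enough, then $\int_\zeta\beta^\e\le k(M+\delta)$ for every $s\in[0,s_1]$ and every
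closed orbit $\zeta$ of $V_{s,\e}$ of period $k\le d$.
\end{Lemma}

\begin{proof}
Let $\e_j\to0$ and let $\zeta_j$ be closed orbits of $V_{s_j,\e_j}$, all with the same period $k\le d$. It
suffices to find a subsequence along which $\limsup\int_{\zeta_j}\beta^{\e_j}\le kM$. By \eqref{close} we may assume
that $\zeta_j$ converges in the $C^1$ topology to a closed orbit $\zeta$ of $V$, possibly multiply covered.

If $\zeta$ is disjoint from $\Gamma$, then $\beta^{\e_j}=\beta$ on $\zeta_j$ for large $j$, and the integrals
converge to $\int_\zeta\beta\le kM$.

Suppose now that $\zeta$ is $\gamma_i$ covered $q$ times, so that $k=qT_i$. For large $j$ the curve $\zeta_j$ lies in
the tube, and $\int_{\zeta_j}\beta_i\to q\int_{\gamma_i}\beta_i$. By \eqref{means} it is enough to obtain
\begin{equation}\label{wind}
\frac{a_i}{2\pi}\int_{\zeta_j}\chi_{\e_j}\,d\theta\le q\,a_i\rho_i,
\end{equation}
for then the upper limit is at most $q\mean\beta{\gamma_i}\le kM$.

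By \eqref{sign} we have $a_i\rho_i\ge0$. So \eqref{wind} holds if $a_i=0$, and also if $\zeta_j$ covers
$\gamma_i$. In the remaining case $\zeta_j$ is disjoint from $\gamma_i$, because $\gamma_i$ is an orbit of
$V_{s_j,\e_j}$. Assume that $a_i>0$, so that $v\ge0$. Write $\zeta_j(\tau)=(\tau,r_j(\tau),\theta_j(\tau))$ for
$\tau\in[0,k]$. Since $r_j\to0$ uniformly, \eqref{field} gives
$$
0\le\dot\theta_j=\psi\,v(\tau,r_j,\theta_j)\le v(\tau,0,\theta_j)+o(1).
$$
The number $l_j=(\theta_j(k)-\theta_j(0))/2\pi$ is an integer and stays bounded. Pass to a subsequence with $l_j=l$
and $\theta_j(0)\to\vartheta_0$. By comparison, the solution of $\dot\vartheta=v(\tau,0,\vartheta)$ starting at
$\vartheta_0$ satisfies $\vartheta(qT_i)\ge\vartheta_0+2\pi l$. The time $qT_i$ map of this equation is increasing
and commutes with the translation by $2\pi$, so iteration gives $q\rho_i\ge l$. As $\dot\theta_j\ge0$ and
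$\chi\le1$, the left side of \eqref{wind} is at most $a_il\le qa_i\rho_i$.

When $a_i<0$ the same argument applies to $-\theta$, $-v$ and $-\rho_i$.
\end{proof}

\subsection{Proof of Proposition~\ref{P1}.}

Fix $\e_0\le\e_*$. Given $d$, take $\e<\e_0$ as in Lemma~\ref{Lthin}. Since $\partial_s\lambda_{s,\e}=\beta^\e$,
Lemma~\ref{LW}(b) gives
$c_d(\lambda_{s_1,\e})-c_d(\lambda_{0,\e})\le d\,s_1(M+\delta)$. By Lemma~\ref{Lwidth},
$$
c_d(\lambda_{s_1,\e_0})-c_d(\lambda_{0,\e_0})\le d\,s_1(M+\delta)+2C\,d\,\e_0^2 .
$$
The forms on the left no longer depend on $d$. We divide by $d$ and use Lemma~\ref{LW}(a):
$$
\frac1A\int_0^{s_1}\!\!\int_Y\beta^{\e_0}\wedge\Omega_{s,\e_0}\,ds\le s_1(M+\delta)+2C\e_0^2 .
$$
Now let $\e_0\to0$. By \eqref{limits} the inner integral converges, uniformly in $s$, to
$$
(1+sa_0)\mean\beta m+\sum_iw_i(s)\int_{\gamma_i}\beta_i=\mean\beta m+O(\delta).
$$
Dividing by $s_1$ and recalling that $A=1+O(\delta)$, we get $\mean\beta m\le M+O(\delta)$. Since $\delta$ is
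arbitrary, the proposition is proved. \qed

\section{Periodic points from prescribed perturbations.}\label{S4}

\subsection{Proof of Theorem~\ref{T2}.}

The flow of a Hamiltonian supported in $U$ preserves $U$. Hence a closed orbit of $V$ or of $V_H$ which meets
$\supp H$ gives a periodic point of $f$ or of $f_H$ in $U$. So Theorem~\ref{T2} is contained in the following.

\begin{Theorem}\label{T5}
Let $f$ be balanced and $H\in C^\infty(Y)$. If no closed orbit of $V$ and no closed orbit of $V_H$ meets $\supp H$,
then $\Cal(H)=0$.
\end{Theorem}

\begin{proof}
The two fields have the same closed orbits, and $H$ vanishes in a neighborhood of each of them. Since
$[\Omega_H]=[\Omega]$, the form $\Omega_H$ is balanced too. Both flows preserve the measure $m$ on $Y$. We write
$\mean\cdot\cdot_H$ for the means with respect to $V_H$.

Let $\alpha$ and $\alpha'$ be the measures given by Theorem~\ref{T4} for $V$ and for $V_H$. Both are limits of
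probabilities carried by finitely many of the common closed orbits. Closed forms on $Y$ are linking forms, so the homology
classes of these probabilities converge to the dual of $[\Omega]$. All these classes lie in the span of a fixed finite set of closed
orbits. Adding combinations of those orbits with coefficients tending to zero, we obtain real combinations of closed orbits
$$
\mu_j\to\alpha,\qquad\nu_j\to\alpha',
$$
whose classes are exactly dual to $[\Omega]$. Each of them is a probability plus a term whose norm tends to zero.

Apply Lemma~\ref{Leq} to both flows. Let $\beta_j$ be the linking form for $V$ with source $\nu_j-m$, and let
$\beta_j'$ be the linking form for $V_H$ with source $\mu_j-m$. By Lemma~\ref{Leq} and Theorem~\ref{T4},
\begin{align}
\mean{\beta_j}{\mu_j-m}&=\mean{\beta_j}{\alpha-m}+o(1)=o(1),\label{first}\\
\mean{\beta_j'}{\nu_j-m}_H&=\mean{\beta_j'}{\alpha'-m}_H+o(1)=o(1).\label{second}
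\end{align}

We have $d(\beta_j-H\,dt)=-\Omega_H$. So $\beta_j-H\,dt$ is a linking form for $V_H$, with source $\nu_j-m$.
Lemma~\ref{Lsym} for $V_H$ and \eqref{second} give
\begin{equation}\label{third}
\mean{\beta_j-H\,dt}{\mu_j-m}_H=\mean{\beta_j'}{\nu_j-m}_H=o(1).
\end{equation}

We now compute the left side directly. As $H$ vanishes near every closed orbit,
$\mean{\beta_j-H\,dt}{\mu_j}_H=\mean{\beta_j}{\mu_j}$. For the same reason Stokes' theorem has no boundary term in
$$
\int_Y\beta_j\wedge d(H\,dt)=\int_Yd\beta_j\wedge H\,dt=-\Cal(H).
$$
Therefore
$$
\mean{\beta_j-H\,dt}m_H=\int_Y(\beta_j-H\,dt)\wedge(\Omega+dH\wedge dt)=\mean{\beta_j}m-2\Cal(H).
$$
So the left side of \eqref{third} equals $\mean{\beta_j}{\mu_j-m}+2\Cal(H)$. Comparing with \eqref{first} we get
$\Cal(H)=0$.
\end{proof}

\subsection{Proof of Corollary~\ref{C1}.}

When $f$ is rational, so is every $f_K$. Theorem~\ref{T5}, with $\Omega_K$ in place of $\Omega$, then says:
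\begin{equation}\label{two}
\begin{gathered}
\text{if no closed orbit of $V_K$ or of $V_{K'}$ meets $\supp(K-K')$,}\\
\text{then }\Cal(K)=\Cal(K').
\end{gathered}
\end{equation}
Taking $K=sH$ and $K'=s'H$ gives the first item.

For the second one, fix a closed ball $B\subset\,]0,1[\times S$. Let $E\subset\{0,1\}^{\mathbb N}$ be the set of
sequences for which no closed orbit of $V_H$ meets $B$. It is a $G_\delta$ set. The ball contains the supports of
infinitely many $H_n$, and $\Cal(H_n)\to0$. Choose among these indices a sequence $n_1<n_2<\cdots$ with
$|\Cal(H_{n_{k+1}})|\le\frac13|\Cal(H_{n_k})|$. Then the number $\sum_ke_{n_k}\Cal(H_{n_k})$ determines all the $e_{n_k}$.
By \eqref{two}, once the other coordinates are fixed, at most one choice of the $e_{n_k}$ gives a point of $E$. By Fubini's
theorem $E$ has probability zero.

Letting $B$ run over a countable basis, we see that almost surely the closed orbits of $V_H$ are dense in $Y$. Then the
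periodic points of $f_H$ are dense in $S$. \qed

\section{Homoclinic polygons.}\label{S5}

We show that the measure $\alpha$ of Theorem~\ref{T4} satisfies Theorem~\ref{T3}. The mass of a polygon will be
approximated by the flux through arcs which join periodic points.

\subsection{The flux through arcs.}

For a 1-chain $c$ made of embedded $C^1$ arcs let $\delta_c$ be its current of integration, with the sign for which
$d1_D=\delta_{\partial D}$. We shall use twice the following remark. A plane arc which is a graph over a line subtends an angle of
absolute value at most $2\pi$ from any point outside it. An embedded $C^1$ arc is a finite union of such graphs, and their number
stays bounded in a $C^1$ neighborhood of the arc.

\begin{Lemma}\label{Lflux}
Let $c$ be an integral combination of embedded $C^1$ arcs whose end points are periodic. Let $u$ be a bounded function on $S$
with $du=\delta_{fc-c}$ in the sense of currents. Then there is a linking form $\beta$ such that
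$$
\int u^-d\mu\le\mean\beta\mu\le\int u^+d\mu
$$
for every $\mu\in\cM$ and all continuous functions with $u^-\le u\le u^+$ almost everywhere for $m$.
\end{Lemma}

\begin{proof}
Let $Q$ be the union of the orbits of the end points and let $\widehat S$ be the blow up of $S$ at $Q$. The map $f$ lifts to
$\widehat S$, and the mapping torus of the lift is a manifold $Y_\Gamma$.

Each arc of $c$ lies in a smooth coordinate disk. There, consider the angle that the arc subtends from a variable point, divided by
$2\pi$ and multiplied by a cut off function equal to one near the arc. This function is bounded and jumps by one across the arc.
Off the arc its differential agrees with a smooth closed form on $\widehat S$. A combination of these functions is a bounded
function $h$ with
$$
dh=\xi+\delta_c\quad\text{on } S-Q,
$$
where $\xi$ is a smooth closed 1-form on $\widehat S$.

Put $g=u\circ f+h\circ f-h$. Since $f^*\delta_{fc}=\delta_c$, we have $dg=f^*\xi-\xi$ on $S-Q$. So $g$ agrees almost everywhere
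with a smooth function on $\widehat S$, which we also call $g$. Take a function $b(t)$ equal to $0$ near $0$ and to $1$ near $1$.
The form $\xi+d(b\,g)$ on $[0,1]\times\widehat S$ equals $\xi$ near $t=0$ and $f^*\xi$ near $t=1$. Hence it defines a closed linking
form $\beta$, and $\mean\beta\mu=\int g\,d\widehat\mu$.

The inequality
$$
\sum_{j=0}^{k-1}g\circ f^j\le\sum_{j=1}^ku^+\circ f^j+2\sup|h|
$$
holds almost everywhere, and by continuity on all of $\widehat S$. Integrate it with respect to $\widehat\mu$, divide by $k$ and
let $k\to\infty$. This gives the upper bound. The lower bound is obtained in the same way.
\end{proof}

\subsection{Periodic points near the vertices.}

Let $D$ be a homoclinic polygon of $p$, with its boundary oriented as usual. Let $F=f^q$ fix $p$ and its branches. By Hartman's theorem
for saddles in dimension two \cite{Har}, there are $C^1$ coordinates on a square around $p$ in which
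$$
F(x,y)=(\ell^{-1}x,\ell y),\qquad\ell>1 .
$$
We choose them so that the two branches which bound $D$ contain the positive half axes. Take $l$ such that $F^l$ sends the stable sides
of $D$ into the $x$ axis and $F^{-l}$ sends the unstable sides into the $y$ axis, in the interior of the square.

Let $z$ be a vertex, and write $F^lz=(a,0)$ and $F^{-l}z=(0,b)$ with $a,b>0$. Since the branches cross at $z$, the map
$$
(a',b')\mapsto F^{2l}(0,b')-(a',0)
$$
has an isolated zero of degree $\pm1$ at $(a,b)$. So for large $n$ there are $(a_n,b_n)\to(a,b)$ with
$$
F^{2l}(\ell^{-2n}a_n,b_n)=(a_n,\ell^{-2n}b_n).
$$
Put $z_n=\ell^{-n}(a_n,b_n)$. The last equation says that $F^{n+l}z_n=F^{-n-l}z_n$. Thus $z_n$ is periodic, and this common image tends to $z$.

For each side of $D$, going from $z$ to $z'$, take the straight segment from $z_n$ to $z_n'$. Let $e^s_n$ be the sum of these segments over the
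stable sides, and $e^u_n$ their sum over the unstable sides. Then $e_n^s+e_n^u$ is a closed polygonal line. Its convex hull $E_n$ lies in the open
positive quadrant and tends to $p$. Hence
\begin{equation}\label{En}
\mu(E_n)\to0\quad\text{for every finite measure }\mu .
\end{equation}

Let $N=q(n+l)$ and consider the closed curve
$$
C_n=f^{-N}e_n^s+f^Ne_n^u .
$$
The map $F^{-n}$ sends the segment from $z_n$ to $z_n'$ linearly onto the segment from $(a_n,\ell^{-2n}b_n)$ to $(a_n',\ell^{-2n}b_n')$. If the side
is stable, this converges to its image by $F^l$. The unstable sides are treated in the same way with $F^n$. So the arcs of $C_n$ converge to the sides of
$D$ in the $C^1$ topology.

\subsection{Proof of Theorem~\ref{T3}.}

The chain
$$
c_n=\sum_{j=0}^{N-1}f^je_n^u-\sum_{j=-N}^{-1}f^je^s_n
$$
is made of embedded $C^1$ arcs with periodic end points, and $fc_n-c_n=C_n-(e_n^s+e_n^u)$.

Let $w_n$ be the winding number of $C_n$ in a coordinate disk containing $D$, and let $w_n'$ be the winding number of $e^s_n+e^u_n$ in the square. Both are
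computed with the orientation of $S$ and extended by zero. They are bounded independently of $n$, by the remark before Lemma~\ref{Lflux}. The function
$u_n=w_n-w_n'$ satisfies $du_n=\delta_{fc_n-c_n}$. Let $\beta_n$ be the linking form given by Lemma~\ref{Lflux}.

Let $K$ be a closed neighborhood of $\partial D$. For large $n$ we have $w_n=1_D$ outside $K$, and $w_n'=0$ outside $E_n$. So there is $C$, independent of $n$ and
$K$, such that almost everywhere
$$
1_{\operatorname{int}D}-C\,1_{K\cup E_n}\le u_n\le1_D+C\,1_{K\cup E_n}.
$$
The left side is lower semicontinuous and the right side is upper semicontinuous. Approximating them monotonically by continuous functions, Lemma~\ref{Lflux} gives
$$
|\mean{\beta_n}\mu-\mu(D)|\le(C+1)\,\mu(K\cup E_n)\qquad\text{for all }\mu\in\cM .
$$
By Theorem~\ref{T4}, $\mean{\beta_n}\alpha=\mean{\beta_n}m$. Letting $n\to\infty$ and using \eqref{En},
$$
|\alpha(D)-m(D)|\le(C+1)\,(\alpha+m)(K).
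$$
Every point of $\partial D$ converges to the orbit of $p$ in the future or in the past, without belonging to it. By Poincar\'e's recurrence theorem $\partial D$ is a null
set for all invariant measures. Shrinking $K$ to $\partial D$ we obtain $\alpha(D)=m(D)$.

Finally, suppose that there are polygons with disjoint interiors, diameters less than $\e$ and total area larger than $1-\e$. Their boundaries are null for $\alpha$ and for $m$,
and the two measures agree on each polygon. So for a continuous function $\varphi$,
$$
\Big|\int\varphi\,d\alpha-\int\varphi\,dm\Big|\le\sup_{d(x,y)\le\e}|\varphi(x)-\varphi(y)|+2\e\sup|\varphi| .
$$
If this holds for every $\e$, then $m=\alpha\in\cP(f)$. \qed

\section{The standard map.}\label{S6}

On the torus $\R^2/\Z^2$ consider the family
$$
f_\lambda(x,y)=\big(x+y+\tfrac\lambda{2\pi}\sin2\pi x,\;y+\tfrac\lambda{2\pi}\sin2\pi x\big),\qquad\lambda\in\R .
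$$
Oliveira and Contreras \cite{OC} showed that for $\lambda>0$, $\lambda\ne4$, each branch of the saddle at the origin contains homoclinic points. Whenever a saddle has a transversal
homoclinic point, the inclination lemma produces a grid of homoclinic polygons. The generic statement in Theorem~\ref{T1} need not apply to any member of this family.
Our results apply to all of them.

\begin{Theorem}\label{T6}
For every $\lambda\in\R$ the following holds.
\begin{enumerate}
\item There is a limit of invariant probabilities of $f_\lambda$ with finite support which gives to every homoclinic polygon of $f_\lambda$ its area.
\item If an open set $U$ contains no periodic point of $f_\lambda$, then it contains a periodic point of $f_\lambda\circ\varphi_H$ for every Hamiltonian $H$ supported in $U$ with $\Cal(H)\ne0$.
\end{enumerate}
\end{Theorem}

\begin{proof}
The second homology of the mapping torus of $f_0$ is generated by a fiber and by the torus swept by the circle $\{y=0\}$ of fixed points. The integrals of $\Omega$ on them are $1$ and $0$.
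So $f_0$ is rational. We have $f_\lambda=f_0\circ\varphi$, where $\varphi(x,y)=(x,y+\frac\lambda{2\pi}\sin2\pi x)$ is generated by a Hamiltonian which does not depend on $y$.
Hence $f_\lambda$ is rational, and Theorems~\ref{T3} and~\ref{T2} apply.
\end{proof}

\end{document}
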